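\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lcm}{lcm}

\title{The longest period of a tiling of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\T(D)$ be the largest least period of a tiling of $\Z$ by translates of one set of diameter at most $D$. The best known bounds were Steinberger's lower bound $\exp((\log D)^2/(4\log\log D))$ and Bir\'o's upper bound $\exp(D^{1/3+\varepsilon})$. We close this gap:
\[
\log \T(D)=\Big(\frac14+o(1)\Big)\frac{(\log D)^2}{\log\log D}.
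\]
In fact we determine $\T(D)$ up to a factor $D^{O(1)}$. For tiles of a fixed cardinality $n$, the longest period has order exactly $D^{\omega(n)}$, where $\omega(n)$ is the number of distinct primes dividing $n$. The upper bounds follow from an exact formula for the least common period of all tilings by an arbitrary given tile.
\end{abstract}

\section{Introduction}

A finite set $A\subset\Z$ is a \emph{tile} if there is a set $B\subset \Z$ such that every integer is uniquely of the form $a+b$ with $a\in A$, $b\in B$. We then write $A\oplus B=\Z$ and call $B$ a \emph{tiling by $A$}. Every tiling is periodic. Following Kolountzakis \cite{Kol}, let $\T(D)$ be the largest least period of a tiling by a set $A$ with $\diam A=\max A-\min A\le D$. This paper determines how fast $\T(D)$ grows.

\subsection*{Previous results}

Newman \cite{New} proved $\T(D)\le 2^D$. Kolountzakis \cite{Kol} proved
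\[
cD^2\le \T(D)\le \exp\big(C\sqrt D\log D\sqrt{\log\log D}\big).
\]
The upper bound was improved by Ruzsa \cite{Ruz} and then by Bir\'o \cite{Biro}, and the lower bound by Steinberger \cite{St09}. The best bounds until now were
\begin{equation}\label{eq:old}
\exp\Big(\frac{(\log D)^2}{4\log\log D}\Big)\le \T(D)\le \exp\big(D^{1/3+\varepsilon}\big),
\end{equation}
the first for infinitely many $D$ \cite{St09} and the second for all $D\ge D(\varepsilon)$ \cite{Biro}. For multiple tilings by multisets, periods of size $\exp(c(D\log D)^{1/3})$ do occur, even for indecomposable tilings \cite{St05}.

More was known under additional hypotheses. Greenfeld and Tao \cite[Corollary 3.5]{GT} gave a bound that is polynomial in $D$ when $|A|$ is fixed. Hu, Wang, Wang and Zhu \cite{HWWZ} found all possible periods when $|A|$ is a prime power. \L aba and Zakharov \cite{LZ} studied tilings whose least period has the same prime factors as $|A|$. Writing $\T^*(D)$ for the maximum over these tilings, they proved $\T^*(D)\le \exp(C(\log D)^2/\log\log D)$ and gave examples with period at least $D^{3/2-\varepsilon}$.

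Recently Prajapati \cite{Pra} proved the Coven--Meyerowitz conjecture. It follows that every tile has \emph{some} tiling of period at most $2\diam A$ when $|A|\ge2$; see \cite[Section 4]{LZ}. That statement gives no bound for the other tilings by the same tile, which are what $\T(D)$ measures.

\subsection*{New results}

Let $P_k$ be the product of the first $k$ primes, and put
\[
\Psi(D)=\max_{k\ge1}\,(D/P_k)^k .
\]

\begin{theorem}\label{thm:main}
For all $D\ge 20$,
\[
D^{-4}\,\Psi(D)\le \T^*(D)\le \T(D)\le D^3\,\Psi(D).
\]
In particular, as $D\to\infty$,
\[
\log\T(D)\sim\log \T^*(D)\sim\frac{(\log D)^2}{4\log\log D}.
\]
\end{theorem}

So the lower bound in \eqref{eq:old} is asymptotically correct in the exponent, including the constant $1/4$. The upper bound comes from the following estimate, in which $\varphi$ is Euler's function.

\begin{theorem}\label{thm:card}
Let $n\ge2$ have exactly $k$ distinct prime factors.
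\begin{enumerate}
\item[(a)] If $A$ is a tile with $|A|=n$ and $\diam A\le D$, then all tilings by $A$ have a common period which is at most
\[
\frac{n}{\varphi(n)}\cdot\frac{D^k}{n^{k-1}} .
\]
\item[(b)] For fixed $n$ and $D\to\infty$, there is a tile $A$ with $|A|=n$ and $\diam A\le D$ that has a tiling of least period at least $(k^{-2k}-o(1))\,D^k/n^{k-1}$.
\end{enumerate}
\end{theorem}

For instance, Kolountzakis's tiles have $15$ elements, and his quadratic periods have the largest order possible for that cardinality.

We now state the exact formula behind Theorem \ref{thm:card}(a). Throughout, $p,q,r$ denote primes, and $1$ is not counted as a prime power. For a positive integer $m$,
\[
m_r \text{ denotes the largest power of $r$ dividing } m \qquad (m_r=1 \text{ if } r\nmid m).
\]
Let $A$ be a tile with $\min A=0$ and $|A|=n\ge2$. Put $A(x)=\sum_{a\in A}x^a$, let $\Phi_s$ be the $s$th cyclotomic polynomial, and set
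\[
S_A=\{\text{prime powers } s:\ \Phi_s(x)\mid A(x)\},\qquad L=\lcm S_A .
\]
The numbers $L$ and $n$ have the same prime factors (Lemma \ref{lem:T1}). Call a positive integer $v$ \emph{$A$-pure} if $v_r\in S_A$ for every prime $r\mid v$. In particular $1$ is $A$-pure.

\begin{definition}
Let $q\mid n$. A prime power $p^e$ is \emph{attached to $q$} if $p\ne q$, $p^e\nmid L$, and
\[
\Phi_{p^eL_qv}(x)\mid A(x)\quad\text{for every $A$-pure $v$ coprime to $pq$.}
\]
Taking $v=1$ shows that there are finitely many such $p^e$. Let $M^{(q)}$ be the least common multiple of $L$ and all prime powers attached to $q$.
\end{definition}

\begin{theorem}\label{thm:structure}
Let $A$ be a tile with $\min A=0$, $\max A=D$ and $|A|=n\ge2$.
\begin{enumerate}
\item[(a)] The least period of every tiling by $A$ divides $\lcm\{M^{(q)}:q\mid n\}$.
\item[(b)] For each prime $q\mid n$, some tiling by $A$ has least period exactly $M^{(q)}$.
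\item[(c)] For each prime $q\mid n$,
\[
M^{(q)}\le 2D\qquad\text{and}\qquad \frac{M^{(q)}}{L}\le \frac{n_q}{\varphi(L_q)}\cdot\frac Dn .
\]
\end{enumerate}
By (a) and (b), the least common period of all tilings by $A$ equals $\lcm\{M^{(q)}:q\mid n\}$.
\end{theorem}

When $n$ is a prime power, this recovers the least common period found in \cite{HWWZ}.

\subsection*{Method}

Each prime power dividing the period is easily seen to be $O(D)$. The difficulty is that very many primes might occur. We show that every prime power that exactly divides the period, and does not divide $L$, is attached to one of the few primes $q\mid n$ (Section \ref{sec:attach}). We then show that the prime powers attached to the same $q$ can all be realized at once by a single modification of one standard tiling (Section \ref{sec:merge}). This forces their least common multiple to be small. Section \ref{sec:bounds} contains the matching constructions.

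Our main external tool is the descent for factorizations of cyclic groups from Prajapati's proof \cite{Pra}. Section \ref{sec:descent} presents it in the form we need, with full proofs. In \cite{Pra} the descent is used to lift Fourier zeros from smaller groups. Here we also use it in the opposite direction. We carry a \emph{nonzero} Fourier coefficient of $B$ down as far as possible, classify the factorizations at which this process stops, and then lift a whole family of zeros of $A$ back up.

\section{Preliminaries}

Let $G$ be a cyclic group of order $N$. We identify subsets of $G$ with their indicator functions, write $*$ for convolution, and put $\wh f(\chi)=\sum_{x\in G}f(x)\chi(x)$ for a character $\chi$. Thus $A\oplus B=G$ means $A*B=1$. In that case $A$ and $B$ are \emph{tiles of $G$}, and each is a \emph{complement} of the other. Tilings of $\Z$ with period $N$ correspond to factorizations of $\Z_N=\Z/N\Z$.

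Characters of $G$ of the same order are Galois conjugate. So for $X\subset G$, whether $\wh X(\chi)=0$ depends only on the order of $\chi$. Put
\[
Z(X)=\{d\mid N:\ \wh X(\chi)=0\text{ for the characters $\chi$ of order } d\}.
\]
If $X\subset\Z_N$ is represented by nonnegative integers and $d\mid N$, then $d\in Z(X)$ if and only if $\Phi_d(x)\mid X(x)$. Let $S_X$ be the set of prime powers in $Z(X)$, and define $X$-pure integers as before. We use two standard facts.

\begin{enumerate}
\item[(F1)] $A\oplus B=G$ if and only if $|A||B|=N$ and every divisor $d>1$ of $N$ lies in $Z(A)\cup Z(B)$.
\item[(F2)] A function $f$ is invariant under a subgroup if and only if $\wh f$ vanishes at all characters that are nontrivial on that subgroup. For $p\mid N$, a character is nontrivial on the subgroup of order $p$ if and only if its order is divisible by $N_p$.
\end{enumerate}

\begin{lemma}[{Coven--Meyerowitz \cite[Lemma 2.1]{CM}}]\label{lem:T1}
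Let $A\oplus B=G$. Then $S_A$ and $S_B$ partition the prime powers dividing $N$. If $|A|_r=r^\alpha$, then $S_A$ contains exactly $\alpha$ powers of $r$. If the factorization comes from a tiling of $\Z$ by $A$, the two definitions of $S_A$ agree.
\end{lemma}

\begin{proof}
Identify $G$ with $\Z_N$ and represent $A,B$ by any nonnegative integers. Let $a$ and $b$ be the numbers of $j\ge1$ for which $\Phi_{r^j}$ divides $A(x)$ and $B(x)$ respectively. Since $\Phi_{r^j}(1)=r$, we have $r^a\le|A|_r$ and $r^b\le |B|_r$, so $r^{a+b}\le N_r$. By (F1), every $j\ge 1$ with $r^j\mid N$ is counted at least once. Hence each such $j$ is counted exactly once, no other $j$ is counted, and $r^a=|A|_r$.
\end{proof}

In particular, all complements $A$ of a given $B$ have the same set $S_A$.

\section{Descent}\label{sec:descent}

The arguments of this section are due to Prajapati \cite{Pra}.

Fix a prime $r\mid N$. Write $G=\langle u\rangle\times K$, where $u$ has order $N_r$ and $r\nmid|K|$. Put $W=\langle ru\rangle$, and let $H=W\times K$ be the subgroup of index $r$. For $X\subset G$, define the \emph{slices} and the \emph{stacks} of $X$ by
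\[
X_i=(X-iu)\cap H\quad(0\le i<r),\qquad
X^\tau=\sum_{i=0}^{r-1}\mathbf 1_{X_i+\tau_i}\quad(\tau\in W^r).
\]
A stack is a nonnegative integer-valued function on $H$ of total mass $|X|$. For $d\mid N$ write
\[
d'=d/\gcd(d,r).
\]
If $\psi$ is a character of $G$ of order $d$, then $\chi=\psi|_H$ has order $d'$, and
\begin{equation}\label{eq:slices}
\wh X(\psi)=\sum_{i=0}^{r-1}\psi(u)^i\,\wh{X_i}(\chi),\qquad
\wh{X^\tau}(\chi)=\sum_{i=0}^{r-1}\chi(\tau_i)\,\wh{X_i}(\chi).
\end{equation}
If $r\nmid d$, then $\psi$ is trivial on $\langle u\rangle$, and therefore
\begin{equation}\label{eq:coprime}
\wh X(\psi)=\wh{X^\tau}(\chi)\qquad(r\nmid d).
\end{equation}

\begin{lemma}\label{lem:slices}
Let $r\mid d\mid N$, and let $\chi$ be a character of $H$ of order $d/r$.
\begin{enumerate}
\item[(i)] If $r^2\mid d$, then $d\in Z(X)$ if and only if $\wh{X_i}(\chi)=0$ for all $i$.
\item[(ii)] If $d_r=r$, then $d\in Z(X)$ if and only if $\wh{X_i}(\chi)$ is independent of $i$.
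\end{enumerate}
In particular, $r\in S_X$ if and only if all slices of $X$ have the same size.
\end{lemma}

\begin{proof}
The polynomial $\sum_i\wh{X_i}(\chi)z^i$ has degree less than $r$. By \eqref{eq:slices}, $d\in Z(X)$ if and only if it vanishes at $\psi(u)$ for all extensions $\psi$ of $\chi$ of order $d$. In case (i) these are $r$ distinct points. In case (ii) they are the primitive $r$th roots of unity, and vanishing there means being a constant multiple of $1+z+\dots+z^{r-1}$.
\end{proof}

\begin{lemma}[Prajapati]\label{lem:stripe}
If $A\oplus B=G$ and $r\in S_A$, then every stack $B^\tau$ is a set, and $A_i\oplus B^\tau=H$ for all $i$ and $\tau$.
\end{lemma}

\begin{proof}
The functions $F_{ij}=A_i*B_j$ on $H$ take values in $\{0,1\}$, because the sum $A+B$ is direct. Let $\chi$ be a character of $H$ of order $m$. By (F1), $rm\in Z(A)\cup Z(B)$. If $\chi$ is nontrivial on $W$, then Lemma \ref{lem:slices}(i) gives $\wh{F_{ij}}(\chi)=0$. So every $F_{ij}$ is $W$-invariant. Moreover, for every $\chi$, Lemma \ref{lem:slices} shows that $\wh{A_i}(\chi)$ is independent of $i$ or $\wh{B_j}(\chi)$ is independent of $j$. Hence
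\begin{equation}\label{eq:rect}
F_{ij}-F_{il}=F_{hj}-F_{hl}\qquad\text{for all } h,i,j,l.
\end{equation}
Fix $x\in H$. For $0\le l<r$, count the representations of $x+lu$ in $A+B$. Using invariance under $ru\in W$, we get $\sum_{i+j\equiv l\ (\mathrm{mod}\ r)}F_{ij}(x)=1$. So the $r\times r$ zero-one matrix $(F_{ij}(x))$ has exactly $r$ ones.

If some row of this matrix has a $1$ in column $j$ and a $0$ in column $l$, then by \eqref{eq:rect} so does every row. Then column $j$ is constant, and by \eqref{eq:rect} all columns are constant. Otherwise all rows are constant. Thus the ones fill exactly one row or exactly one column.

Let $U$ be the set of $x\in K$ at which they fill a row, and let $f_{ij}=F_{ij}|_K$. On $H$ we have $F_{0j}*F_{i0}=F_{00}*F_{ij}$. By $W$-invariance, dividing this identity by $|W|$ gives $f_{0j}*f_{i0}=f_{00}*f_{ij}$ on $K$. Summing over $i$ and $j$,
\[
\Big(\sum_jf_{0j}\Big)*\Big(\sum_if_{i0}\Big)=r\,f_{00}*\mathbf 1_K\equiv0\pmod r .
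\]
Modulo $r$, the two factors on the left are $\mathbf 1_K-\mathbf 1_U$ and $\mathbf 1_U$. Thus $\mathbf 1_U*\mathbf 1_U\equiv|U|\mathbf 1_K$, and the $r$-fold convolution power of $\mathbf 1_U$ is congruent to $|U|^{r-1}\mathbf 1_K$. Multiplication by $r$ permutes $K$, so by the Frobenius identity this power is also congruent to the indicator of $\{rx:x\in U\}$. That indicator is therefore constant, and $U=\emptyset$ or $U=K$.

If $U=K$, then $F_{ij}$ is independent of $j$, and so is its mass $|A_i||B_j|$. Then $r\in S_B$, contrary to Lemma \ref{lem:T1}. So $U=\emptyset$, and $\sum_jF_{ij}=1$ for every $i$. By $W$-invariance,
\[
A_i*B^\tau(x)=\sum_jF_{ij}(x-\tau_j)=1\qquad(x\in H).
\]
This also forces $B^\tau\le1$.
\end{proof}

Define the \emph{descendants} of a tile $X$ of $G$, with respect to $r$, to be its slices if $r\in S_X$, and its stacks if $r\notin S_X$. This definition does not involve a complement of $X$. The hypothesis of the next lemma is symmetric in $A$ and $B$.

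\begin{lemma}\label{lem:descent}
Let $A\oplus B=G$.
\begin{enumerate}
\item[(a)] $A'\oplus B'=H$ for every descendant $A'$ of $A$ and every descendant $B'$ of $B$.
\item[(b)] $S_{A'}=\{s':s\in S_A,\ s\ne r\}$ for every descendant $A'$ of $A$. In particular, if $v$ is $A$-pure, then $v'$ is $A'$-pure.
\item[(c)] Let $d\mid N$, and suppose that $d_r\ne r$ or $r\in S_A$. If $d'\in Z(A')$ for every descendant $A'$ of $A$, then $d\in Z(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Exactly one of $S_A,S_B$ contains $r$, so this is Lemma \ref{lem:stripe}.

(b) We prove the formula for both factors, and so may assume $r\in S_A$. The map $s\mapsto s'$ is a bijection from the prime powers $s\neq r$ dividing $N$ to the prime powers dividing $N/r$. If $s\in S_B$, then $s'\in S_{B^\tau}$. This follows from \eqref{eq:coprime} when $r\nmid s$, and from Lemma \ref{lem:slices}(i) when $r^2\mid s$. Since $|B^\tau|=|B|$, Lemma \ref{lem:T1} gives $|S_{B^\tau}|=|S_B|$. This proves the formula for $B^\tau$. The formula for $A_i$ follows, because $S_{A_i}$ and $S_{B^\tau}$ partition the prime powers dividing $N/r$.

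(c) Let $\psi$ have order $d$, and put $\chi=\psi|_H$. If $r\in S_A$, use \eqref{eq:slices}. If $r\notin S_A$ and $r\nmid d$, use \eqref{eq:coprime}. In the remaining case $r\notin S_A$ and $r^2\mid d$, so $\chi(w)\ne1$ for some $w\in W$. Compare the stack with $\tau=0$ to the stack with $\tau_i=w$ and all other entries $0$. This gives $(\chi(w)-1)\wh{A_i}(\chi)=0$. So all $\wh{A_i}(\chi)$ vanish, and $\wh A(\psi)=0$.
\end{proof}

\begin{corollary}[The Coven--Meyerowitz condition (T2); \cite{Pra}]\label{cor:T2}
If $A$ is a tile of $G$, then every $A$-pure $d>1$ lies in $Z(A)$.
\end{corollary}

\begin{proof}
Use induction on $N$. If $d$ is prime, then $d\in S_A$. Otherwise descend with respect to a prime $r\mid d$. For every descendant $A'$, the number $d'>1$ is $A'$-pure, so $d'\in Z(A')$. If $d_r=r$, then $r\in S_A$ by purity. So Lemma \ref{lem:descent}(c) applies.
\end{proof}

\section{Attaching the prime powers of the period}\label{sec:attach}

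The following proposition is the main step. For the induction it is essential that $q$ is chosen before $A$, because the same $q$ must serve for all descendants of $A$.

\begin{proposition}\label{prop:key}
Let $B$ be a tile of a cyclic group $G$ of order $N$, and let $p\mid N$. Suppose that $N_p\in S_B$ and that $B$ is not invariant under the subgroup of order $p$. Then there is a prime $q\ne p$ such that every complement $A$ of $B$ satisfies $q\mid |A|$ and
\begin{equation}\label{eq:key}
N_pL_qv\in Z(A)\qquad\text{for every $A$-pure $v$ coprime to $pq$},
\end{equation}
where $L=\lcm S_A$.
\end{proposition}

\begin{proof}
We use induction on $N$. By (F2), the set
\[
\Omega=\{d\mid N:\ N_p\mid d,\ d\notin Z(B)\}
\]
is nonempty.

\medskip\noindent
\emph{Case 1: there are $d\in\Omega$ and a prime $r\mid N$ such that $d_r\ne r$ or $r\in S_B\setminus\{p\}$.}

Descend with respect to $r$. We first note that
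\begin{equation}\label{eq:Np}
N_p\ne r .
\end{equation}
This is clear if $r\neq p$. If $r=p$, the case hypothesis gives $N_p=d_p\ne p$.

By Lemma \ref{lem:descent}(c) applied to $B$, some descendant $B'$ has $d'\notin Z(B')$. Fix such a $B'$. By \eqref{eq:Np} and Lemma \ref{lem:descent}(b), the number $|H|_p=(N_p)'$ exceeds $1$ and belongs to $S_{B'}$. It divides $d'$, so by (F2) the set $B'$ is not invariant under the subgroup of order $p$. The induction hypothesis therefore applies to $B'\subset H$ and $p$. Let $q\ne p$ be the prime it provides.

Now let $A$ be any complement of $B$, and let $A'$ be any descendant of $A$. By Lemma \ref{lem:descent}(a), $A'$ is a complement of $B'$. Hence $q$ divides $|A'|$, and $S_{A'}$ contains a power of $q$. By Lemma \ref{lem:descent}(b), $S_A$ contains a power of $q$ different from $r$. It follows that $q\mid|A|$, that
\begin{equation}\label{eq:Lq}
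L_q\ne r,
\end{equation}
and that $(L_q)'$ is the largest power of $q$ in $S_{A'}$.

Let $v$ be $A$-pure and coprime to $pq$, and put $w=N_pL_qv$. The three factors are pairwise coprime, so
\[
w'=(N_p)'\,(L_q)'\,v' .
\]
Here $v'$ is $A'$-pure and coprime to $pq$. By the choice of $q$, we have $w'\in Z(A')$, and this holds for every descendant $A'$. If $w_r=r$, then \eqref{eq:Np} and \eqref{eq:Lq} force $v_r=r$, so $r\in S_A$ by purity. Thus Lemma \ref{lem:descent}(c) gives $w\in Z(A)$, as required.

\medskip\noindent
\emph{Case 2: there are no such $d$ and $r$.}

Then $d_r=r$ for all $d\in\Omega$ and all primes $r\mid N$. Let $R$ be the product of the primes other than $p$ that divide $N$. We get
\[
N_p=p,\qquad \Omega=\{pR\}.
\]
Let $A$ be any complement of $B$. No prime dividing $R$ lies in $S_B$. So all of them lie in $S_A$, and $R$ divides $|A|$. We show that $R$ is prime and that $|A|=R$.

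Let $B_0,\dots,B_{p-1}$ be the slices of $B$ with respect to $p$. They lie in the subgroup $K$ of order $N/p$. Since $p\in S_B$, they all have size
\begin{equation}\label{eq:size}
\frac{|B|}p=\frac{|K|}{|A|}\le\frac{|K|}{R}.
\end{equation}
Let $\chi$ be a character of $K$. By Lemma \ref{lem:slices}(ii) and $\Omega=\{pR\}$, the numbers $\wh{B_j}(\chi)$ are all equal if and only if the order of $\chi$ is different from $R$. So there are $i,j$ with $B_i\ne B_j$, and the Fourier transform of
\[
g=\mathbf 1_{B_i}-\mathbf 1_{B_j}
\]
is supported on characters of order exactly $R$. In particular $g$ is invariant under the subgroup $RK=\{Rx:x\in K\}$, which has order $|K|/R$.

Since $|B_i|=|B_j|$, the function $g$ takes both values $1$ and $-1$. Thus each of $B_i,B_j$ contains a coset of $RK$. Comparing with \eqref{eq:size}, we obtain
\[
|A|=R,\qquad B_i=x+RK,\qquad B_j=y+RK,\qquad x-y\notin RK .
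\]
As $R$ is squarefree, there is a prime $q\mid R$ with $x-y\notin qK$. A character $\chi$ of $K$ of order $q$ has kernel $qK\supset RK$, so
\[
\wh g(\chi)=|RK|\,(\chi(x)-\chi(y))\ne0 .
\]
Hence $R=q$. This prime does not depend on $A$. We now have $|A|=q$ and $S_A=\{q\}$, so \eqref{eq:key} asserts only that $pq\in Z(A)$. This follows from (F1), because $pq\notin Z(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(a)]
Let $B$ be a tiling by $A$ of least period $N$, and reduce modulo $N$. Let $p\mid N$. By minimality of $N$, the set $B\subset\Z_N$ is not invariant under the subgroup of order $p$. If $N_p\nmid L$, then $N_p\notin S_A$, so $N_p\in S_B$. Proposition \ref{prop:key} then says that $N_p$ is attached to some prime $q\mid n$. So in all cases $N_p$ divides some $M^{(q)}$.
\end{proof}

\section{Merging the prime powers attached to one prime}\label{sec:merge}

We prove parts (b) and (c) of Theorem \ref{thm:structure}. Fix a prime $q\mid n$, and put
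\[
N=M^{(q)},\qquad G=\Z_N=\bigoplus_{r\mid N}\Z_{N_r},\qquad I=\{p:\ p\mid N/L\}.
\]
For each $p\in I$, the prime power $N_p$ is attached to $q$. For each prime $r\mid N$ outside $I$, we have $N_r=L_r\in S_A$. Also $q\notin I$. Let $t\in G$ have order $q$. By (F2), a character $\chi$ of order $d$ satisfies
\begin{equation}\label{eq:t}
\chi(t)\ne1\iff d_q=L_q .
\end{equation}

We use the standard complement of Coven and Meyerowitz \cite{CM}. For $r\mid N$, let $C_r\subset\Z_{N_r}$ be the set of sums $\sum_jc_jr^{j-1}$ with $0\le c_j<r$, where $j$ runs over the positive integers with $r^j\mid N$ and $r^j\notin S_A$. Its polynomial is the product of $\Phi_{r^j}(x)$ over these $j$. We have $0\in C_r$, and $|C_r|=N_r/n_r$ by Lemma \ref{lem:T1}. For $J\subset I$ put
\[
C^J=\bigoplus_{r\mid N,\ r\notin J}C_r,\qquad C=C^{\emptyset}.
\]
For a character $\chi$ of order $d$,
\begin{equation}\label{eq:C}
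\wh{C^J}(\chi)\ne0\iff d_r\in S_A\cup\{1\}\ \text{ for all primes } r\notin J .
\end{equation}
In particular, $\wh C(\chi)\ne0$ exactly when $d$ is $A$-pure. Corollary \ref{cor:T2}, applied to any tiling by $A$, gives $\Phi_d(x)\mid A(x)$ for all $A$-pure $d>1$. Since also $|A||C|=N$, Fourier inversion gives $A*C=1$, where $A$ is reduced modulo $N$ with multiplicities. Hence $A$ injects into $G$, and $A\oplus C=G$. Put
\[
E^J=A\oplus C^J .
\]

\begin{lemma}\label{lem:merge}
$E^I+t=E^I$.
\end{lemma}

\begin{proof}
If $I=\emptyset$, then $E^I=G$. Otherwise $C^I=\bigcap_{p\in I}C^{\{p\}}$, and uniqueness of representation in $A\oplus C$ gives
\[
E^I=\bigcap_{p\in I}E^{\{p\}}.
\]
So it suffices to show that $E=E^{\{p\}}$ is invariant under $t$ for each $p\in I$.

Let $g=\mathbf 1_E-\mathbf 1_{E+t}$. Then
\[
\wh g(\chi)=\wh A(\chi)\,\wh{C^{\{p\}}}(\chi)\,(1-\chi(t)).
\]
Suppose that the order $d$ of $\chi$ is divisible by $N_p$. If the last two factors are nonzero, then \eqref{eq:t} and \eqref{eq:C} give $d=N_pL_qv$, with $v$ being $A$-pure and coprime to $pq$. In that case $\wh A(\chi)=0$, since $N_p$ is attached to $q$. Thus $\wh g(\chi)=0$ whenever $N_p\mid d$. By (F2), $g$ is invariant under the subgroup $V$ of order $p$.

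Since $N_p\notin S_A$, we have $V\subset C_p$. The sum $E\oplus C_p=G$ is direct, so $E$ contains no coset of $V$. But $E\setminus(E+t)=\{x:g(x)=1\}$ is a union of cosets of $V$ contained in $E$. It is therefore empty, and $E=E+t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(b)]
By Lemma \ref{lem:merge}, the translates of $A$ placed at $C^I$ cover the same set after they are shifted by $t$. Hence
\[
B=(C\setminus C^I)\cup(C^I+t)
\]
is a complement of $A$ in $G$, and the union is disjoint. Let $\chi$ have order $N$. Then $\wh{C^I}(\chi)\ne0$ and $\chi(t)\ne1$. If $I=\emptyset$, then $\wh B(\chi)=\chi(t)\wh C(\chi)\neq0$. If $I\ne\emptyset$, then $\wh C(\chi)=0$, so $\wh B(\chi)=(\chi(t)-1)\wh{C^I}(\chi)\ne0$. As $\chi$ is injective, $B$ is not invariant under any nonzero element of $G$. So the corresponding tiling of $\Z$ has least period $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(c)]
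Lemma \ref{lem:merge} gives $\wh A(\chi)\wh{C^I}(\chi)(1-\chi(t))=0$ for all $\chi$. By \eqref{eq:t} and \eqref{eq:C}, $\wh A(\chi)=0$ whenever the order $d$ of $\chi$ satisfies
\begin{equation}\label{eq:zeros}
d_q=L_q,\qquad d_r\in S_A\cup\{1\}\ \text{ for all } r\notin I .
\end{equation}
This includes $d=N$, so $A(e^{2\pi i/N})=0$. If $N>2D$, this number would have positive imaginary part. So $N\le2D$.

Next we count the characters satisfying \eqref{eq:zeros}, one prime component at a time.
\begin{itemize}
\item The $q$-component has $\varphi(L_q)$ choices.
\item For $p\in I$, the $p$-component is arbitrary. It has $N_p\ge (N_p/L_p)\,n_p$ choices, since $L_p\ge n_p$ by Lemma \ref{lem:T1}.
\item For any other prime $r\mid N$, write $n_r=r^\alpha$. The set $S_A$ contains $\alpha$ distinct powers of $r$. So the $r$-component has at least $1+\varphi(r)+\dots+\varphi(r^\alpha)=n_r$ choices.
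\end{itemize}
Distinct characters give distinct roots of the polynomial $A(x)$, which has degree $D$. Therefore
\[
D\ge\varphi(L_q)\cdot\frac NL\cdot\frac n{n_q}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:card}}\label{sec:bounds}

\begin{proof}[Proof of Theorem \ref{thm:card}(a)]
Translate $A$ so that $\min A=0$. By Theorem \ref{thm:structure}, all tilings by $A$ have the common period
\[
\lcm\{M^{(q)}:q\mid n\}\le L\prod_{q\mid n}\frac{M^{(q)}}L
\le L\prod_{q\mid n}\frac{n_q\,D}{\varphi(L_q)\,n}
=\frac L{\varphi(L)}\cdot\frac{D^k}{n^{k-1}} .
\]
Since $L$ and $n$ have the same prime factors, $L/\varphi(L)=n/\varphi(n)$.
\end{proof}

The lower bounds come from shifting columns in a tiling by boxes, the idea used in \cite{Kol,St09}. The version below does not require the auxiliary integers to be coprime to $n$. This is what gives the lower bound for $\T^*$.

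\begin{lemma}\label{lem:construct}
Let $n=s_1\cdots s_k$, where $s_1,\dots,s_k$ are powers of distinct primes. Let $u_1,\dots,u_k$ be positive integers with $\gcd(u_j,s_j)=1$ for each $j$, and put $U=\lcm(u_1,\dots,u_k)$. Then there is a tiling $A\oplus B=\Z$ with
\[
|A|=n,\qquad \diam A\le kn(u_1+\dots+u_k),
\]
whose least period $M$ satisfies $nU\mid M$ and $M\mid knU$.
\end{lemma}

\begin{proof}
Put $h_j=u_jn/s_j$ and
\[
Q=\Big\{\sum_{j=1}^kc_jh_j:\ 0\le c_j<s_j\Big\}.
\]
The number $h_j$ is a unit modulo $s_j$ and is divisible by $s_l$ for $l\ne j$. So $Q$ is a complete residue system modulo $n$, and $Q\oplus n\Z=\Z$. Also $\diam Q\le n\sum_ju_j$.

Since $\{0,h_j,\dots,(s_j-1)h_j\}+nu_j\Z=h_j\Z$, the set $Q+nu_j\Z$ is invariant under translation by $h_j$. Therefore
\[
B_j=(n\Z\setminus nu_j\Z)\cup(h_j+nu_j\Z)
\]
is a tiling by $Q$ with period $nu_j$. The sum of $e^{2\pi ib/(nu_j)}$ over $b\in B_j$ modulo $nu_j$ equals $e^{2\pi i/s_j}-1$ if $u_j>1$, and $e^{2\pi i/s_j}$ if $u_j=1$. It is nonzero, so $nu_j$ is the least period of $B_j$.

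Now dilate by $k$ and use one of these tilings in each residue class modulo $k$:
\[
A=\{kx:x\in Q\},\qquad B=\bigcup_{j=1}^k\{j+kb:b\in B_j\}.
\]
Then $A\oplus B=\Z$, and $knU$ is a period of $B$, so $M\mid knU$. Translation by $kM$ preserves $B$ and each residue class modulo $k$. So $M$ is a period of every $B_j$, and $nU\mid M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:card}(b)]
Put $y=D/(k^2n)$, and let $u_1,\dots,u_k$ be the $k$ largest primes not exceeding $y$. By the prime number theorem each is $(1-o(1))y$, and for large $D$ they are coprime to $n$. Lemma \ref{lem:construct} gives a tile of diameter at most $D$ and a tiling of least period at least $nu_1\cdots u_k=(1-o(1))\,ny^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Upper bound.} A one-point tile has only the tiling of period $1$. Let $A$ be a tile with $\diam A\le D$, and suppose that $n=|A|\ge2$ has $k$ distinct prime factors. Then $P_k\le n\le D+1$. By Theorem \ref{thm:card}(a), every tiling by $A$ has least period at most
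\[
\frac{n^2}{\varphi(n)}\Big(\frac Dn\Big)^k\le(D+1)^2\,\Psi(D)\le D^3\,\Psi(D).
\]

\emph{Lower bound.} Choose $k$ with $\Psi(D)=(D/P_k)^k$. Since $(D/6)^2>D/2>1$ for $D\ge20$, we have $k\ge2$ and $P_k\le D$. Put $y=D/(k^2P_k)$. We claim that $\T^*(D)\ge y^k$. This is trivial if $y<1$, so assume $y\ge1$.

Let $s_1,\dots,s_k$ be the first $k$ primes, and put $s_{k+1}=s_1$. Let $u_j$ be the largest integer of the form $s_{j+1}^e$, $e\ge0$, that does not exceed $y$. Then $\gcd(u_j,s_j)=1$, the $u_j$ are pairwise coprime, and $u_j>y/s_{j+1}$. So $U>y^k/P_k$. Apply Lemma \ref{lem:construct} with $n=P_k$. It gives a tile of diameter at most $D$ and a tiling whose least period $M$ satisfies
\[
P_kU\mid M,\qquad M\mid kP_kU .
\]
Thus $M>y^k$. Every prime factor of $kU$ divides $P_k$, so $M$ has the same prime factors as $|A|=P_k$. This proves the claim. Finally, $k^k\le(k!)^2\le P_k^2\le D^2$, so
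\[
\T^*(D)\ge k^{-2k}\,\Psi(D)\ge D^{-4}\,\Psi(D).
\]

\emph{Asymptotics.} Put $\ell=\log D$, so that $\log\Psi(D)=\max_kk(\ell-\log P_k)$. By the prime number theorem, $\log P_k\sim k\log k$. The choice $k=\lfloor\ell/(2\log\ell)\rfloor$ has $\log P_k\sim\ell/2$, and gives
\[
\log\Psi(D)\ge\Big(\frac14-o(1)\Big)\frac{\ell^2}{\log\ell}.
\]
For the reverse inequality, fix $0<\varepsilon<1$. If $k\le\ell/(\log\ell)^2$, then $k(\ell-\log P_k)\le\ell^2/(\log\ell)^2$. If $\ell$ is large and $k>\ell/(\log\ell)^2$, then $\log P_k\ge(1-\varepsilon)k\log\ell$, and so
\[
k(\ell-\log P_k)\le k\ell-(1-\varepsilon)k^2\log\ell\le\frac{\ell^2}{4(1-\varepsilon)\log\ell}.
\]
Hence $\log\Psi(D)\sim\ell^2/(4\log\ell)$. Both $\log\T(D)$ and $\log\T^*(D)$ differ from $\log\Psi(D)$ by $O(\ell)$, which completes the proof.
\end{proof}

\end{document}
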